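# Lens rigidity for planar non-trapping obstacles and for generic obstacles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every non-trapping planar obstacle is determined by its lens data among all $C^2$ obstacles. In every dimension, we give an explicit residual class of smooth obstacles in which travelling times determine the scattering rays, with no assumption on trapping or conjugate points. Non-trapping members of this class are determined by their lens data among all $C^2$ obstacles.

## 1. Introduction

Fix an open ball $M\subset\mathbb R^n$, $n\ge2$, centred at $0$. An *obstacle* is a compact, possibly disconnected domain $K\subset M$ with $C^2$ boundary and connected complement $\Omega_K=\mathbb R^n\setminus K$. Let $X$ be the manifold of strictly inward unit vectors on $\partial M$.

For almost every $\rho\in X$, the billiard ray issued from $\rho$ leaves $M$ after a *travelling time* $t_K(\rho)$, with exit point and direction $S_K(\rho)$. Two obstacles have the *same lens data* if $(t_K,S_K)=(t_L,S_L)$ almost everywhere. They have the *same rays* if their trajectories from almost every $\rho$ coincide. When the generalized billiard flow is well defined, $X'_K\subset X$ denotes the set of non-trapped rays.

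### Previous results

Uniqueness is known for star-shaped obstacles [2], and within the class of finite disjoint unions of strictly convex bodies for $n\ge3$ (Noakes and Stoyanov [4]). See [5] for planar unions and [6] for a Riemannian extension.

Stoyanov [1] records the case of general non-trapping obstacles as an open problem. The best result I know is his: $K=L$ provided that **both** obstacles satisfy the following conditions.

- **(A0)** A non-degeneracy condition, which in particular makes the generalized flow continuous.
- **(A1)** The trapped incoming rays form a totally disconnected set.
- **(A2)** Outside a locally finite union of codimension-two submanifolds of $X'_K$, no ray has two conjugate points on the boundary.

His main theorem [1, Theorem 2.3] assumes a conjugacy of the flows that is the identity outside $M$. This implies equal lens data. Under (A0), such a conjugacy is obtained from travelling times or from the scattering length spectrum ([1, Theorem 2.2], quoting [2, 3]).

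Whether (A2) is generic is left open in [1]. Condition (A1) is not generic: it fails for every union of two or more strictly convex planar bodies (Gansemer; see [5]).

### New results

A *double normal* is a segment in $\overline{\Omega_K}$ perpendicular to $\partial K$ at both ends. It carries a periodic ray, so a non-trapping obstacle has none.

**Theorem A.** *Let $n=2$. Suppose that either*

1. *$K$ has no double normal, or*
2. *the generalized flow of $K$ is well defined and continuous, and $X'_K$ is connected.*

*Then every obstacle with the same lens data as $K$ equals $K$.*

This settles lens rigidity for non-trapping planar obstacles. Conditions (A0) and (A1) imply hypothesis 2. So for $n=2$ it removes from [1, Theorem 2.3] both condition (A2) and every hypothesis on $L$.

Near each of its points, a smooth boundary is the graph of a function of $n-1$ of the standard coordinates. We call the Taylor coefficients of that function the *Taylor coefficients of the boundary* at that point.

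**Definition.** A $C^\infty$ obstacle is *transcendental* if, for any finitely many distinct boundary points and any such graph representations, the Taylor coefficients at these points are algebraically independent over $\mathbb Q$ after finitely many are deleted.

Transcendental obstacles form a residual set in the $C^\infty$ topology (Proposition 3).

**Theorem B.** *Let $K,L\subset\mathbb R^n$ be transcendental. If $t_K=t_L$ almost everywhere on an open set $O\subset X$, then their trajectories from almost every $\rho\in O$ coincide.*

Here arbitrary trapping is allowed, only times are used, and the data may be local.

**Theorem C.** *Let $K\subset\mathbb R^n$ be transcendental, with $X'_K$ connected. Then every obstacle $L$ with the same lens data has the same rays. In particular, $L=K$ if $K$ is non-trapping.*

Obstacles with the same rays have the same *illuminated boundary*, meaning the closure of the set of reflection points of these rays. The data determine nothing more, since the rest of the boundary can be pushed inward without effect, as in Livshits' example [1]. If the trapped set of $K$ has measure zero in phase space, having the same rays implies $K=L$ (Section 2).

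Call an obstacle *tame* if it is $C^\infty$ and no line has infinite-order contact with its boundary. Transcendental obstacles are tame. For tame obstacles, the non-trapping cases of Theorems A and C need only the times:

**Proposition D.** *If $K,L$ are tame, $K$ is non-trapping, and $t_K=t_L$ almost everywhere, then $K$ and $L$ have the same lens data.*

**Scope.** For $n\ge3$ I do not prove rigidity of every non-trapping obstacle. In those dimensions (A0) and (A2) are replaced by a different hypothesis, which is proved to be generic, and Theorem B also dispenses with (A1).

**Sources of ideas.** The sweep in Section 3 is inspired by the planar escape functions of Morawetz, Ralston and Strauss [7]. The transcendence condition adapts one used by Le Gal [8] in o-minimality. Section 6 follows the strategy of continuation from free rays used in [1, 2, 4].

## 2. Preliminaries

Put $d=n-1$, so that $\dim X=2d$. Let $\nu=\nu_K$ be the outward unit normal. A transversal reflection adds a positive multiple of $\nu$ to the velocity.

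A ray is *ordinary* if it leaves $M$ after finitely many transversal reflections and has no other contact with $K$. We use these standard facts [9, 10].

- Almost every trajectory has only transversal contacts, finitely many in bounded time. The flow preserves Liouville measure.
- The set $X_K\subset X$ of ordinary rays is open and has full measure.
- A transversal reflection is a local symplectic diffeomorphism of the space of oriented lines. In particular, the $j$-th reflection point and outgoing direction $(x_j,v_j)$ are local coordinates on $X_K$.

For tame obstacles we also use the Melrose–Sjöstrand theory [11, §24.3]. The generalized flow is well defined and continuous. Call a tangency *diffractive* if the line touches $K$ from outside with exactly quadratic contact. A non-trapped ray either has finitely many contacts, all transversal or diffractive, or reaches a higher-order tangency along a straight segment after finitely many transversal reflections.

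Since $\Omega_L$ is connected,
$$\Omega_K\subset\Omega_L\ \text{ and }\ \partial K\subset L\quad\Longrightarrow\quad K=L. \tag{1}$$
Suppose that $K,L$ have the same rays and the trapped set of $K$ is null. The common rays are then dense in $\Omega_K$, and their reflection points are dense in $\partial K$. So (1) gives $K=L$.

Let
$$I=\overline{K\triangle L}.$$
The obstacles agree near every point outside $I$. A trajectory of one obstacle that avoids $I$ is therefore a trajectory of the other.

**Lemma 1.** *Let $K,L$ have the same lens data. An ordinary $K$-ray cannot meet $I$ exactly once, at a reflection point $x$, if either*

*(a) $x\notin L$, or*

*(b) $x\in\partial L$ and $\nu_L(x)=\nu_K(x)$.*

*The same holds with $K$ and $L$ exchanged.*

*Proof.* (a) Near $x$ we have $I=K$, so all nearby rays have the same property. Choose one in $X_L$. Its $L$-ray agrees with it up to the time of that reflection. Tracing both backward from their common exit state and time shows that they also agree afterwards. The $L$-ray thus has a corner outside $L$, which is impossible.

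(b) Near $x$, both obstacles are subgraphs of small slope over the common tangent plane. As $x\in I$, there are points $y$ arbitrarily near $x$ on one graph and strictly above the other. Consider the trajectory reflected at $y$ with the same incoming direction as the given ray. Near $x$ it lies above both graphs, except at $y$. Elsewhere it follows the given ray closely and avoids $I$. This contradicts (a). ∎

*Proof of Proposition D.* By compactness, $t_K$ is bounded. By continuity of the flow, the same bound holds for $t_L$ on all of $X$. Identify outgoing states with the open unit ball bundle in $T^*\partial M$. Then $\Psi=S_LS_K^{-1}$ is a homeomorphism of this bundle, equal to the identity near $|p|=1$.

The first variation formula gives $S_K^*(p\,dq)=\langle v,dq\rangle+dt_K$. Hence $\Psi$ preserves $p\,dq$, and with it the radial field $p\,\partial_p$, on the open set $S_K(X_K\cap X_L)$.

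The complement of this set comes from rays with a tangency. It is covered by countably many smooth images of $(2d-1)$-manifolds, namely open subsets of the unit tangent bundles of $\partial K$ and $\partial L$. By Sard's theorem, for almost every unit covector $(q,p)$, the segment $\{(q,sp):0<s<1\}$ meets this complement in a countable set.

Write $\Psi(q,sp)=(Q(s),sP(s))$. Then $(Q,P)$ is continuous and locally constant off a closed countable set, so it is constant. It equals $(q,p)$ near $s=1$. Thus $\Psi$ is the identity. ∎

## 3. Proof of Theorem A

Suppose $K\ne L$. Write $\Omega=\Omega_K$ and $F=I\cap\overline\Omega$. By (1), $F$ is nonempty. Call a state $(x,v)$ *clear* if its forward $K$-trajectory is ordinary and avoids $F$ at positive times.

Call $z\in F$ *exposed* if there is a unit vector $e$ with the following properties. Here $w=\nu(z)$ if $z\in\partial K$, and $w=e$ otherwise.

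- We have $\langle w,e\rangle>0$, and near $z$ the set $F$ lies in $H=\{x:\langle x-z,e\rangle\le0\}$.
- For every small $\varepsilon>0$, almost all states near $(z+\varepsilon w,w)$ are clear.

**Lemma 2.** *There are no exposed points.*

*Proof.* Let $z$ be exposed. We first show that if $z\in L$, then $z\in\partial L$ and $\nu_L(z)=w$. If $w=e$, this follows from the local inclusion $L\subset K\cup H$. If $w\ne e$, then $\partial K$ has points outside $H$ arbitrarily near $z$. The obstacles agree near these points, and we pass to the limit.

Near $z$, each obstacle is therefore either empty or a subgraph of small slope in direction $w$. Since $z\in I$, there are boundary arcs of one obstacle, arbitrarily near $z$, that lie outside the other. Rays leaving such an arc in directions near $w$ stay above both graphs and enter a neighbourhood in which almost all states are clear.

So for almost every nearly normal reflection on this arc, both halves of the ray are ordinary and avoid $I$. This contradicts Lemma 1(a). ∎

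A *chord* is a segment $\ell=[a,b]$ with endpoints on $\partial K$ and interior in $\Omega$, together with a unit normal $e$. With $u=(b-a)/|\ell|$, we always have $\langle\nu(b),u\rangle\le0$. Call the chord *admissible* if:

- **(C1)** The numbers $\langle\nu(a),e\rangle$ and $\langle\nu(b),e\rangle$ are nonnegative, and their maximum $\eta(\ell)$ is positive.
- **(C2)** $\ell\cap F=\emptyset$, and almost every state on $\ell$ with $\langle v,e\rangle>0$ is clear.
- **(C3)** Some path joins an interior point of $\ell$ to $F$, starts on the side opposite to $e$, and lies in $\Omega\setminus\ell$ apart from its endpoints.

### Step 1. An admissible chord exists

Suppose $F\not\subset\operatorname{int}\operatorname{conv}K$. Then $\max_F\langle\cdot,e\rangle\ge\max_K\langle\cdot,e\rangle$ for some $e$, and a maximizing point of $F$ is exposed. Hence $F\subset\operatorname{int}\operatorname{conv}K$.

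Take a path through $\Omega$ from $\partial M$ to $F$. Its last point on $\partial\operatorname{conv}K$ lies on a chord contained in a support line. This chord is admissible.

### Step 2. Admissible chords have length at least some $\varepsilon_0>0$

If $\ell$ is short enough, then near $\ell$ the obstacle is a subgraph of small slope over the line of $\ell$. By (C1), the upward direction is $e$. By (C3), the closed region between $\ell$ and the graph meets $F$.

Reflections in this region increase $\langle v,e\rangle$. So almost every rising trajectory keeps rising until it crosses $\ell$. By (C2), a highest point of $F$ in the region is exposed, a contradiction.

### Step 3. Every admissible chord yields a shorter one

Label the endpoints so that $\eta:=\eta(\ell)=\langle\nu(a),e\rangle$. Choose $r>0$ so that $K$ has interior tangent discs of radius $r$ everywhere, and so that
$$|\nu(x)-\nu(y)|\le\eta/10,\qquad|\langle\nu(x),x-y\rangle|\le|x-y|/10$$
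for $x,y\in\partial K$ with $|x-y|\le3r$. Put $\delta=\min(r,\eta^2\varepsilon_0)/100$. We can keep $\delta$ bounded below whenever $\eta$ is.

Let $a'=a-\delta\nu(a)$, and let $\Delta$ be the closed triangle $aba'$. Its side $(a,a']$ lies in $\operatorname{int}K$. For $x\in\Delta\setminus\{b\}$, let $\phi(x)$ be the angle $abx$, so that $\phi\le\eta/50$. Put
$$e(x)=\cos\phi(x)\,e-\sin\phi(x)\,u.$$
This is the unit normal to $x-b$ pointing towards smaller $\phi$. We claim that
$$\langle\nu(x),e(x)\rangle>0\qquad\text{for }x\in\Delta\cap\partial K,\ x\ne b. \tag{2}$$
It suffices to show $\langle\nu(x),e\rangle\ge\eta/2$. There are three cases.

- If $|x-a|\le3r$, this follows from the choice of $r$.
- If $|x-b|\le3r$, the secant $x-b$ is nearly parallel to $\ell$, so $|\langle\nu(b),u\rangle|\le1/5$. By (C1), $\langle\nu(b),e\rangle\ge9/10$. Hence $\langle\nu(x),e\rangle\ge4/5$.
- Otherwise, the centre $x-r\nu(x)$ of the interior tangent disc projects into the open chord, which the closed disc misses. The height of the centre above $\ell$ therefore has absolute value greater than $r$. As $x$ has height in $[-\delta,0]$, the centre has height less than $-r$. Hence $\langle\nu(x),e\rangle>1-\delta/r$.

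The angular momentum $\mu=|x-b|\langle v,e(x)\rangle$ is constant in free flight. By (2), it increases at reflections in $\Delta$. Also $\dot\phi=-\mu/|x-b|^2$. So almost every trajectory starting in $\Delta$ with $\mu>0$ has decreasing $\phi$ and stays in $\Delta$ until it crosses $\ell$.

If $F$ met $\Delta$, a point $z\in F\cap\Delta$ minimizing $\phi$ would therefore be exposed, with vector $e(z)$. Thus $F\cap\Delta=\emptyset$.

The path in (C3) leaves $\Delta$ for the last time through a chord $\ell'\subset[a',b]$. Give $\ell'$ the normal $e(a')$. It satisfies (C3), and (C2) follows from the monotonicity just proved. Condition (C1) follows from (2) and $\langle\nu(b),e(a')\rangle\ge0$.

Finally, the disc of radius $\delta$ about $a'$ lies in $K$. Hence
$$|\ell'|\le|a'-b|-\delta\le|\ell|+\delta\sqrt{1-\eta^2}+\frac{\delta^2}{2\varepsilon_0}-\delta\le|\ell|-\frac{\delta\eta^2}{4}.$$

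### Step 4. Conclusion

Iterating from Step 1 gives admissible chords $\ell_k$, with normals $e_k$ and triangles $\Delta_k$. The length estimate forces $\eta_k:=\eta(\ell_k)\to0$. By Step 2, a subsequence converges to a double normal $\ell_\infty$. This contradicts hypothesis 1.

Assume hypothesis 2 instead. Almost every trajectory leaving $\ell_k$ on the side $e_k$ crosses $\Delta_{k-1},\dots,\Delta_0$ in turn and escapes. Retracing this passage recovers its initial state from its exit state. The reversed rays therefore form subsets of $X$ of Liouville measure $2|\ell_k|\ge2\varepsilon_0$, nested up to null sets. So some non-trapped ray meets every $\ell_k$.

Join this ray to a ray missing $\operatorname{conv}K$ by a compact arc $\alpha$ in the connected open set $X'_K$. Travelling times are bounded on $\alpha$. The rays of $\alpha$ that meet $\ell_k$ form a nonempty proper closed subset. Let $\rho_k$ be one of its boundary points in $\alpha$.

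For large $k$, the ray $\rho_k$ meets $\ell_k$ with $|\langle v,e_k\rangle|\le2\eta_k$. Indeed, a reflection at an endpoint changes $\langle v,e_k\rangle$ by at most $2\eta_k$. If the bound failed, the ray would cross the line of $\ell_k$ there, and so would all nearby rays. That line enters $\operatorname{int}K$ beyond both endpoints, so all nearby rays would meet $\ell_k$.

A limit of the $\rho_k$ is thus a non-trapped ray with a state on $\ell_\infty$ and parallel to it. Such a state is periodic, a contradiction. ∎

## 4. Transcendental obstacles

**Proposition 3.** *Let $N$ be a closed $d$-manifold. Among the $C^\infty$ embeddings $N\to M$ that bound obstacles, those bounding transcendental obstacles form a residual set.*

*Proof.* Fix $m$, $r\ge1$, and a graph direction for each of $m$ points. Let $Q$ be the total number of Taylor coefficients of order at most $r$ at these points. The coefficients define a submersion from an open subset of the multijet space $J^r_m(N,\mathbb R^n)$ to $\mathbb R^Q$.

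Let $V$ be an algebraic set defined over $\mathbb Q$, of dimension less than $Q-md$. Its real points form a finite union of manifolds of codimension greater than $md$. By the multijet transversality theorem [12, II.4.13], the coefficients of a generic embedding avoid $V$ at every $m$-tuple of distinct points.

There are countably many choices in all. So generically the coefficients always have transcendence degree at least $Q-md$. A transcendence basis selected in order of increasing degree then omits at most $md$ of them. ∎

We use transcendence in the following form.

**(T)** *Given finitely many distinct boundary points and a finitely generated field $\mathbf k\subset\mathbb R$, there is $r_0$ such that the coefficients of order at least $r_0$ are algebraically independent over the field generated by $\mathbf k$ and the coefficients of lower order.*

Indeed, the number of coefficients of order at most $r$, minus their transcendence degree over $\mathbf k$, is bounded and nondecreasing in $r$. So it is eventually constant.

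Property (T) implies tameness, since a line with infinite-order contact gives a linear relation in every order.

Next consider a smooth family of broken lines, with parameter $\zeta$ near $0$, reflecting transversally on graphs $f_1,\dots,f_m$. Let $f_j^{[r]}$ be the degree-$r$ part of the Taylor series at $x_j(0)$. Let $\pi_j\zeta\in\mathbb R^d$ be the linear part of the graph coordinates of $x_j(\zeta)$. Each intersection is found by the implicit function theorem, and the reflection law is rational in $\nabla f_j$. This gives two facts.

**(P)** The Taylor coefficients of the reflection points, directions and lengths are polynomials in those of the $f_j$ and of the initial state. These polynomials are defined over a finitely generated field determined by the broken line at $\zeta=0$.

**(V)** Adding to $f_j$ a homogeneous polynomial $h$ of degree $r\ge3$ changes $x_j(\zeta)$ by $O(|\zeta|^r)$, and changes $v_j(\zeta)$ by
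$$B_j\nabla h(\pi_j\zeta)+O(|\zeta|^r).$$
Here $B_j:\mathbb R^d\to v_j(0)^\perp$ is the derivative of the reflected direction with respect to the slope. It is invertible, because the normal is recovered smoothly as $(v_j-v_{j-1})/|v_j-v_{j-1}|$.

The next lemma says that transcendental mirrors never focus a curve of rays from one point to another. Reflection points are allowed to repeat.

**Lemma 4.** *Let $K$ be transcendental, and fix $x_0,x_{k+1}\in\mathbb R^n$. Suppose that $x_1(\tau),\dots,x_k(\tau)\in\partial K$ and unit vectors $v_0(\tau),\dots,v_k(\tau)$ are smooth and satisfy*
$$x_{i+1}-x_i=l_iv_i\quad(l_i\in\mathbb R),\qquad v_i-v_{i-1}=\kappa_i\nu(x_i)\quad(\kappa_i>0).$$
*Then $\dot x_i(0)=0$ for all $i$.*

*Proof.* Pass to Taylor series in $\mathbb R[[\tau]]$, and put $\Lambda=\sum l_i$. Any derivation $\partial$ of this ring has $\langle v_i,\partial v_i\rangle=0$. If it kills $x_0$ and $x_{k+1}$, then
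$$\partial\Lambda=\sum_{i=0}^k\langle v_i,\partial x_{i+1}-\partial x_i\rangle=-\sum_{i=1}^k\kappa_i\langle\nu(x_i),\partial x_i\rangle. \tag{3}$$
Taking $\partial=d/d\tau$ shows that $\Lambda$ is a constant.

Apply (T) at the distinct points among $x_1(0),\dots,x_k(0)$. Take $\mathbf k$ generated by $\Lambda$ and the coordinates of $x_0$, $x_{k+1}$ and all $x_i(0)$.

In characteristic zero, a derivation can be prescribed freely on algebraically independent elements and then extended to any larger field. So for large $r$ there is a derivation $D$ of $\mathbb R$ that kills $\mathbf k$ and acts on the coefficients of each graph series by
$$(Df)(\xi)=\pm|\xi|^{2r}.$$
Choose each sign to be that of the vertical component of $\nu$.

Let $D$ act coefficientwise on $\mathbb R[[\tau]]$. Let $\xi_i(\tau)$ be the graph coordinates of $x_i(\tau)$, centred so that $\xi_i(0)=0$. We have $D(f(\xi_i))=\nabla f(\xi_i)\cdot D\xi_i+(Df)(\xi_i)$, so (3) becomes
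$$0=\sum_{i=1}^k\frac{\kappa_i\,|\xi_i(\tau)|^{2r}}{\sqrt{1+|\nabla f_i(\xi_i)|^2}}.$$
The coefficient of $\tau^{2r}$ forces every $\dot\xi_i(0)$ to vanish. ∎

**Corollary 5.** *Let $K$ be transcendental and $i<j$. In each local fibre of $x_i$ in $X_K$, the rays at which $(x_i,x_j)$ are local coordinates are dense.*

*Proof.* Otherwise the constant rank theorem gives a regular curve of rays with $x_i$ and $x_j$ fixed. Along it $\dot v_i\ne0$, hence $\dot x_{i+1}\ne0$. So $j>i+1$, and Lemma 4 is contradicted. ∎

## 5. Proof of Theorem B

### Step 1. The Taylor series of the travelling time

By Corollary 5, on a dense open subset of $X_K$ the reflection points are distinct and the $d$-dimensional spaces $\ker dx_j$ are pairwise transversal. Fix such a ray, with $m$ reflections. As coordinates $\zeta$, use suitable Cartesian components of the initial point and direction, centred at this ray.

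Let $T_j(x,v)$ be the remaining travelling time from a state near $(x_j,v_j)$. Put $c_j=B_j^{\mathsf T}\partial_vT_j(x_j,v_j)\in\mathbb R^d$. Both $c_j$ and $\pi_j$ depend only on the ray and the 2-jets of the mirrors. By (P) and (V), for $r\ge3$,
$$t_K^{[r-1]}=\sum_{j=1}^m(\partial_{c_j}f_j^{[r]})\circ\pi_j+P_r. \tag{4}$$
The coefficients of $P_r$ are polynomials, over a fixed finitely generated field, in boundary coefficients of order less than $r$.

We claim that all $c_j$ are nonzero on a dense open set. For $j=m$, the function $T_m$ is the distance to $\partial M$ along a line. So $c_m=0$ only if that line passes through $0$.

Suppose that $c_j=0$ on an open set, with $j<m$. Choose a ray there with $c_m\ne0$. The function $v\mapsto T_j(x_j,v)$ is locally constant. Expand it as in (4). By transversality, $\pi_m$ is invertible on this $d$-parameter family. So for every $r\ge3$ we obtain a nontrivial linear relation among the coefficients of order $r$, over the field generated by the lower ones. This contradicts (T).

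### Step 2. Counting transcendence degrees

Take a ray in $O\cap X_K\cap X_L$ with the properties of Step 1 for both obstacles. Such rays form a dense open subset of $O$. Let $y_1,\dots,y_{m'}$ be its $L$-reflection points. Let $E_1,\dots,E_s$ be the distinct spaces among all the $\ker dx_j$ and $\ker dy_j$. Then $s\ge\max(m,m')$, and we may assume $s\ge1$.

Let $\mathbf k_r$ be generated by the fixed fields in (4) and by the coefficients of order at most $r$ of all $m+m'$ mirrors. Put $N_r=\binom{r+d-1}{d-1}$.

By (4), the equality $t_K^{[r-1]}=t_L^{[r-1]}$ is a linear system over $\mathbf k_{r-1}$ for the $(m+m')N_r$ coefficients of order $r$. A nonzero directional derivative maps homogeneous polynomials of degree $r$ onto those of degree $r-1$. The rank of the system is therefore
$$\dim\,(V_1^{r-1}+\dots+V_s^{r-1}),$$
where $V_i^q$ is the space of homogeneous polynomials of degree $q$ on $\mathbb R^{2d}/E_i$.

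For $l\ne i$ choose $w_{il}\in E_l\setminus E_i$. The operator $\prod_{l\ne i}\partial_{w_{il}}$ kills $V_l^{r-1}$ for $l\ne i$, and maps $V_i^{r-1}$ onto $V_i^{r-s}$. So the rank is at least $sN_{r-s}$, and for large $r$,
$$\operatorname{trdeg}(\mathbf k_r/\mathbf k_{r-1})\le(m+m')N_r-sN_{r-s}.$$
Summing over $r$ gives
$$\operatorname{trdeg}(\mathbf k_r/\mathbb Q)\le(m+m'-s)\frac{r^d}{d!}+O(r^{d-1}).$$
Since each obstacle is transcendental, the left side is at least $\max(m,m')\,r^d/d!-O(r^{d-1})$. Hence $s\le\min(m,m')$. It follows that $m=m'=s$, and that the two lists of kernels agree up to order.

### Step 3. Matching the reflections

The set where a given permutation matches the two lists is closed. So every open set of the rays in Step 2 contains a smaller one on which $\ker dx_j=\ker dy_{\sigma(j)}$ for a fixed permutation $\sigma$. There, $y_{\sigma(j)}$ is constant on the local fibres of $x_j$.

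Suppose inductively that $\sigma(i)=i$ and $x_i=y_i$ on this open set, for all $i<j$. The maps $x_i$ are submersions, so the corresponding mirrors agree. Both rays therefore approach their $j$-th reflection along the same oriented line. On a fibre of $x_j$, this line ranges over an open set of lines through the fixed point $x_j$.

If $\sigma(j)>j$, the mirrors of $L$ focus these lines to the fixed point $y_{\sigma(j)}$. The point $y_j$ varies on the fibre, since $\ker dy_j\ne\ker dy_{\sigma(j)}$. This contradicts Lemma 4 for $L$. So $\sigma(j)=j$. All these lines then pass through the fixed point $y_j$, and hence $y_j=x_j$.

The trajectories thus agree on a dense subset of $O\cap X_K\cap X_L$, and by continuity on all of it. ∎

## 6. Proof of Theorem C

Theorem A covers $n=2$, so let $n\ge3$. Let $G\subset X_K$ be the open set of rays that avoid $I$. We prove that $G=X_K$.

Call the segments of a ray between reflections its *legs*. A first-order variation $\xi$ of the ray gives a normal displacement field $J_\xi$, affine on each leg. The symplectic form
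$$\omega(\xi,\chi)=\langle J_\xi,J_\chi'\rangle-\langle J_\xi',J_\chi\rangle$$
has the same value on all legs.

Suppose a leg is tangent at $y$ to a hypersurface with unit normal $\nu$. Define the variation $\chi_y$ by $J(y)=0$ and $J'=\nu$, ignoring the contact at $y$. Then
$$\omega(\xi,\chi_y)=\langle J_\xi(y),\nu\rangle. \tag{5}$$

### 6.1. Continuation through ordinary rays

**Lemma 6.** *$G$ is closed in $X_K$.*

*Proof.* Otherwise there is a point $\rho_0\in X_K\setminus G$ on the boundary of a coordinate ball contained in $G$. Let $\gamma$ be its $K$-ray. As a limit of rays in $G$, it does not enter $\operatorname{int}L$. For the same reason, $\partial K$ and $\partial L$ have the same oriented 2-jet at each of its reflection points.

*Part 1: $\gamma$ has no other contact with $L$.* Suppose it has. Each such contact $y$ is a tangency. By (5), the nonzero functional $\omega(\cdot,\chi_y)$ is nonnegative on the half-space of directions pointing into the ball. Hence all the $\chi_y$ are positive multiples of one vector $\chi$. In particular, there is at most one such $y$ on each leg.

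Let $\rho\to\rho_0$ in $X_K\cap X_L$. We claim that its $L$-ray follows $\gamma$, with one transversal reflection near each $x_j$ and a possibly empty group of reflections near each $y$. The points of this group tend to $y$, and the sum $\kappa_y$ of the sizes of their velocity jumps tends to $0$.

Only the passage near $y$ needs proof. There $L$ is a subgraph of small slope. Let $c(t)$ be the $L$-ray, and let $\bar c(t)$ be the straight continuation of its arriving segment. The difference $c-\bar c$ is a nonnegative combination of nearly vertical normals. So $c(t)\in L$ forces $\bar c(t)\in L$. Since the contact $y$ is isolated, the reflections are confined to an $o(1)$-neighbourhood of $y$.

Each of them increases $\langle\dot c,\nu_L(y)\rangle$ by $1+o(1)$ times the size of its jump. This quantity starts at $o(1)$ and is at most $o(1)$ just before the last reflection. That reflection is therefore nearly tangential too, and $\kappa_y\to0$.

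Now label each segment of the $L$-ray. A segment following the $j$-th leg of $\gamma$ gets the point $\sigma$ near $\rho_0$ whose $K$-ray has its $j$-th leg on the same line. The first label is $\rho$. So is the last, since the lens data agree.

The group near $y$ changes the label by $\kappa_y(\chi_y+o(1))$. The reflection near $x_j$ changes it by $o(|\sigma-\rho_0|)$, because the two reflection maps have the same value and derivative at $\gamma$. With $\varepsilon=|\rho-\rho_0|$ and $\kappa=\sum_y\kappa_y$, we get
$$0=\sum_y\kappa_y\chi_y+o(\varepsilon+\kappa).$$
The $\chi_y$ all point the same way, so $\kappa=o(\varepsilon)$. Every label is therefore $\rho+o(\varepsilon)$.

By density, we can take $\rho=\rho_0+\varepsilon\xi+o(\varepsilon)$ with $\omega(\xi,\chi)<0$. Its $L$-ray passes through $y+\varepsilon J_\xi(y)+o(\varepsilon)$. By (5), this point lies in $\operatorname{int}L$, a contradiction.

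*Part 2.* Near each $x_j$, both boundaries are graphs of small slope. Together with Part 1, this shows that a ray near $\rho_0$ lies in $G$ exactly when none of its reflection points lies in $I$.

Among nearby points of $\partial G$, choose $\rho_1$ for which $A=\{j:x_j(\rho_1)\in I\}$ has the fewest elements. By Lemma 1(b), $|A|\ge2$. By minimality, every point of $\partial G$ near $\rho_1$ has $x_j\in I$ for all $j\in A$. So near $\rho_1$, a connected local fibre of such an $x_j$ that meets $G$ cannot meet $\partial G$, and must lie in $G$.

Take $i<j$ in $A$. The local fibre of $x_i$ through $\rho_1$ is disjoint from $G$ and is a limit of fibres in $G$. It therefore lies in $\partial G$. By Corollary 5, it contains a point $\rho_2$ at which $(x_i,x_j)$ are coordinates. In a product neighbourhood of $\rho_2$, the set $G$ is nonempty and is a union of fibres of each coordinate. It is thus the whole neighbourhood, contradicting $\rho_2\notin G$. ∎

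### 6.2. Generic tangent rays

By a *path* we now mean a broken line that reflects transversally off $K$ at its vertices, all other contacts being ignored.

**Lemma 7.** *Consider paths that start at a diffractive tangency $z$ and then make $k\ge1$ reflections. Put $J=J_{\chi_z}$. The paths with $J\wedge J'=0$ on the last leg form a closed nowhere dense set.*

*Proof.* These paths form a $(2d-1)$-manifold, with the initial tangent state $(z,v_0)$ as local coordinate. Since the tangency is diffractive, the line of each leg depends immersively on the path. Suppose that $J\wedge J'=0$ on the last leg for an open set of paths.

We may shrink this set so that $J(x_k)\ne0$. This is automatic for $k=1$, and follows by induction on $k$ otherwise.

We may also assume that $z=x_0,x_1,\dots,x_k$ are distinct. Indeed, suppose $x_i=x_j$ on an open set, with $i<j$. Since $2d-1>d$, there is a regular curve of paths on which this point is fixed. Along it $\dot v_i\ne0$, hence $\dot x_{i+1}\ne0$, contradicting Lemma 4.

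Move $(z,v_0)$ along the geodesic of $\partial K$ that it generates, with parameter $\tau$. Then $\dot z=v_0$, and $\dot v_0$ is a nonzero multiple of $\nu(z)$. So the variation field is a nonzero multiple of $J$, and
$$\dot x_k\wedge v_k\wedge\dot v_k\equiv0,\qquad \dot x_k(0)\wedge v_k(0)\ne0.$$

By (P) and the geodesic equation, each Taylor coefficient of this trivector is a polynomial in the boundary coefficients. By (V), the coefficient of $\tau^{r-2}$ depends on $f_k^{[r]}$ through the term
$$(r-1)\,\dot x_k(0)\wedge v_k(0)\wedge B_k\nabla f_k^{[r]}(\dot\xi_k(0)),$$
where $\xi_k$ denotes the graph coordinates of $x_k$. The gradient of a homogeneous polynomial at a nonzero point is arbitrary, and $n\ge3$. So this linear function of $f_k^{[r]}$ is nonzero for every $r\ge3$, contradicting (T). ∎

Tracing paths backward from tangent states gives countably many smooth maps from open subsets of the unit tangent bundle of $\partial K$ into $X$. At a higher-order tangency, the differential is not injective. Near a diffractive tangency $z$, the image is a hypersurface with tangent space $\ker\omega(\cdot,\chi_z)$.

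Let $Y\subset X$ be the union of:

1. the images of the higher-order tangencies;
2. the images of the diffractive states that start a forward or backward path in the exceptional sets of Lemma 7;
3. the transversal intersections of pairs of the above hypersurfaces.

All three sets are $\sigma$-compact. The first has zero $(2d-1)$-dimensional Hausdorff measure, by the area formula. The second is a countable union of compact nowhere dense subsets of hypersurfaces. The third is a countable union of $(2d-2)$-manifolds. Each therefore has topological dimension at most $2d-2$, and so does $Y$, by the countable closed sum theorem. Such a set cannot disconnect a $2d$-manifold. (For these facts see [13, Chapters III, IV, VII].) Hence $X'_K\setminus Y$ is connected.

Consider a non-ordinary ray in $X'_K\setminus Y$. Its tangencies are diffractive, and for each tangency $z$ the field $J_{\chi_z}$ vanishes nowhere else along the ray. Two tangencies would give non-proportional vectors $\chi_z$, hence a transversal intersection. So the ray has exactly one tangency.

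### 6.3. Continuation through a tangent ray

Let $\rho_0\in\overline G$ be such a ray, tangent at $z$. We show that it avoids $I$.

The tangency hypersurface divides a neighbourhood of $\rho_0$ into two connected subsets of $X_K$. Rays in $W_+$ miss $K$ near $z$, and rays in $W_-$ reflect there once. By Lemma 6, one of these sets lies in $G$.

Let $y$ be any other point along the ray. Since $J_{\chi_z}(y)\ne0$, some rotation of the leg about $y$ has $\omega(\xi,\chi_z)\ne0$. Rotating both ways gives rays through $y$ in both $W_+$ and $W_-$. (If $y$ comes after $z$, trace backward.) Hence $y\notin I$.

If $W_-\subset G$, some ray of $G$ reflects at $z$, so $z\notin I$.

Suppose instead that $W_+\subset G$. Shifting nearby tangent lines outward shows that rays of $W_+$ cover $\Omega_K$ near $z$. Thus $L\subset K$ near $z$. A ray of $W_-$ close to $\rho_0$ can then meet $I$ only at its reflection point near $z$. By Lemma 1(a), that point belongs to $L$. These points fill a neighbourhood of $z$ in $\partial K$. So $\partial K\subset L\subset K$ near $z$, the boundaries agree there, and again $z\notin I$.

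Combining this with Lemma 6, every ray in $\overline G\cap(X'_K\setminus Y)$ avoids $I$, and so do all nearby rays. Since $X_K$ is dense, this set is open as well as closed in $X'_K\setminus Y$. It is nonempty, as rays close to $\partial M$ miss both obstacles. By connectedness it is all of $X'_K\setminus Y$.

Therefore $G$ is dense in $X_K$, and Lemma 6 gives $G=X_K$. So $K$ and $L$ have the same rays. If $K$ is non-trapping, (1) gives $K=L$. ∎
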